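\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\dv}{div}
\def\p{\partial}
\def\bu{\mathbf u}
\def\bn{\mathbf n}
\def\bD{\mathbf D}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\inc{\mathrm{in}}

\begin{document}
\title[Transonic flows with shocks and sonic surfaces]{Structural Stability of Transonic Flows with Shocks and Sonic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

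\begin{abstract}
We determine which one dimensional steady flows of the full Euler system with an external force are structurally stable under multidimensional perturbations. The flow may contain any finite number of shocks and nondegenerate sonic points. The nozzle has a closed cross section and may be flat, spherical or of de Laval type. Stability holds if and only if the Mach number increases through every sonic point and no shock resonates with an eigenvalue of the cross section. A shock has no resonance if the Mach number is increasing just ahead of it, and exactly one otherwise. In particular we obtain rotational flows without symmetry in which a subsonic layer lies between a free shock and a free sonic surface, so that the shock is located by the smoothness of the flow and not by an exit condition. The proof penalizes the pressure in the subsonic region, which turns the Euler system into a symmetric positive system.
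\end{abstract}

\maketitle

\section{Introduction and main results}

A gas driven through a nozzle crosses the speed of sound in two ways. It becomes supersonic smoothly at a throat, and it returns to subsonic speed through a shock whose position adjusts to the conditions downstream. This picture goes back to Courant and Friedrichs \cite{CF} and has been analyzed in detail for one dimensional models \cite{Liu,EGM}. A basic question is which of the one dimensional flows survive when the symmetry of the data is broken.

Multidimensional transonic shocks in nozzles were constructed for potential flows in \cite{ChenF,XY}. For the Euler system with a given exit pressure, Li, Xin and Yin \cite{LXY09,LXY13} proved structural stability in two dimensional divergent nozzles, and Fang and Xin \cite{FX} located the shock in almost flat ones. Spherical shocks were treated by Liu, Xu and Yuan \cite{LXuY} under a condition on the background flow. Weng and Xin \cite{WXcyl} and Weng \cite{Wsph} needed no such condition for cylindrical and spherical shocks. Weng and Yang \cite{WY} showed that an accelerating force stabilizes an isentropic shock in a flat two dimensional nozzle. The three dimensional case is in \cite{WZZ}, and small forces are studied in \cite{WYsmall}.

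Smooth transitions have been studied separately. We refer to Kuz'min \cite{Kuz} and Wang and Xin \cite{WangX} for potential flows, and to \cite{BDX} for the Euler--Poisson system. Weng and Xin obtained accelerating flows with vorticity in a quasi two dimensional model \cite{WX2d}, and three dimensional irrotational and Beltrami flows with an external force \cite{WX3d}. Recently Weng and Yang \cite{WYspiral} treated three dimensional spiral flows whose radial velocity remains subsonic.

In the nozzle problems above, a subsonic region always touches the entrance or the exit, where boundary data control it. If the nozzle has a second throat, or the force changes sign, the gas behind a shock may become supersonic again. The subsonic layer then lies between two unknown surfaces, and the shock is located only by the requirement that the flow pass the sonic surface smoothly. Such flows are familiar in models of stellar winds and accretion \cite{HT,Fukue}, but we know of no multidimensional stability theorem for them. We prove one here, as part of a necessary and sufficient criterion for an arbitrary sequence of shocks and nondegenerate sonic points.

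Let $(\Sigma,g)$ be a smooth closed connected Riemannian manifold of dimension $d\geq1$, and put $n=d+1$. The nozzle is
\[
\Omega=(L_0,L_1)\times\Sigma\ni(x,y),\qquad\text{with the metric }dx^2+R(x)^2g,
\]
where $R$ is smooth and positive on $[L_0,L_1]$. A flat torus with $R=1$ gives a flat nozzle, the unit sphere with $R=x$ gives a spherical shell in $\mathbb R^n$, and a function $R$ with local minima gives a nozzle with throats. Lateral walls are discussed in Remark \ref{rem-scope}. The steady full Euler system with force potential $\Phi$ reads
\begin{equation}\label{euler}
\begin{cases}
\Div(\rho\bu)=0,\\
\Div(\rho\bu\otimes\bu)+\Grad p=\rho\Grad\Phi,\\
\Div(\rho\bu B)=0,
\end{cases}
\qquad B=\frac{|\bu|^2}2+\frac{c^2}{\gamma-1}-\Phi,
\end{equation}
where $c^2=\gamma p/\rho$ and $\gamma>1$. The symbols $\nabla$, $\dv$ and $\Delta$ are reserved for $(\Sigma,g)$. Write $\bu=u\p_x+R^{-1}w$ with $w$ tangent to $\Sigma$. We use the unknowns
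\[
U=(P,u,w,S),\qquad P=\frac1\gamma\log p,\qquad S=P-\log\frac\rho\gamma,
\]
so that $S$ is an entropy and $c^2=e^{(\gamma-1)P+S}$.

We begin with one dimensional flows. Let $\Phi=\bar\Phi(x)$ be smooth. A \emph{background flow} consists of points $L_0=s_0<s_1<\dots<s_{N+1}=L_1$, with $N\geq0$, and smooth solutions $\bar U_i=(\bar P,\bar u,0,\bar S)(x)$ on $[s_i,s_{i+1}]$ with $\bar u>0$. These are joined at $s_1,\dots,s_N$ by normal shocks satisfying the entropy condition. We assume that the Mach number $\bar M=\bar u/\bar c$ differs from $1$ at $L_0$ and $L_1$, and that $\bar M'\neq0$ at every sonic point.

The quantities $J=R^d\bar\rho\bar u$ and $\bar B$ are constant on $[L_0,L_1]$. On each piece $\bar S$ is constant and
\begin{equation}\label{mach}
(\bar M^2-1)\frac{(\bar M^2)'}{\bar M^2}=(\gamma+1)\frac{\bar\Phi'}{\bar c^2}+d\big(2+(\gamma-1)\bar M^2\big)\frac{R'}R .
\end{equation}
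Each $\bar U_i$ extends as a solution a short distance $\delta_0$ beyond the adjacent shocks. We take $\delta_0$ so small that $\bar U_i$ has no sonic point within distance $\delta_0$ of them.

Across a shock with normal upstream Mach number $M>1$, the entropy $S$ increases by an amount $\mathfrak s(M)$. The normal shock relations give $\mathfrak s(1)=0$ and
\[
\frac{d\mathfrak s}{d(M^2)}=\frac{2(\gamma-1)(M^2-1)^2}{M^2(2\gamma M^2-\gamma+1)((\gamma-1)M^2+2)}>0 .
\]
To the shock at $s_i$ we attach the numbers
\begin{equation}\label{kappa}
\nu_i=\bar u(s_i-0)-\bar u(s_i+0)>0,\qquad \kappa_i=\frac d{dx}\mathfrak s(\bar M(x))\Big|_{x=s_i-0}.
\end{equation}
Thus $\kappa_i$ has the sign of the right side of \eqref{mach} just ahead of the shock. The first lemma shows that a shock between two sonic points occurs for an open set of forces.

\begin{lemma}\label{lem-1d}
Let $R=1$. Suppose that $\bar\Phi$ has exactly three critical points $x_0<x_1<x_2$, all interior, and that $x_0,x_2$ are nondegenerate minima with $\bar\Phi(x_0)<\bar\Phi(x_2)$. For any $J>0$ and $\bar B>-\bar\Phi(x_0)$ there is a smooth flow whose Mach number $\bar M_0$ increases through $1$ at $x_0$. If
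\[
\frac{\bar B+\bar\Phi(x_2)}{\bar B+\bar\Phi(x_0)}<\exp\Big(\frac{2\gamma}{\gamma+1}\mathfrak s(\bar M_0(x_1))\Big),
\]
then there is a background flow with one shock $s_1\in(x_0,x_1)$, with $\kappa_1>0$, and with two sonic points $x_0,x_2$, at both of which $\bar M'>0$.
\end{lemma}

\begin{proof}
A flow with entropy $S$ solves $E_S(\bar u)=\bar B+\bar\Phi$, where
\[
E_S(u)=\frac{u^2}2+\frac{e^{\gamma S}}{\gamma-1}\Big(\frac J{\gamma u}\Big)^{\gamma-1}.
\]
We have $E_S''>0$. The minimum of $E_S$ is attained at the sonic state and has the form $E_*(S)=C_Je^{2\gamma S/(\gamma+1)}$. Choose $S_0$ with $E_*(S_0)=\bar B+\bar\Phi(x_0)$. By the Morse lemma, the subsonic root for $x<x_0$ and the supersonic root for $x>x_0$ form a smooth flow with $\bar M_0'(x_0)>0$.

By \eqref{mach}, $\bar M_0'>0$ on $(x_0,x_1)$. Hence there is $s_1\in(x_0,x_1)$ such that $S_1=S_0+\mathfrak s(\bar M_0(s_1))$ satisfies $E_*(S_1)=\bar B+\bar\Phi(x_2)$. The state behind a shock at $s_1$ is strictly subsonic, so $\bar\Phi(s_1)>\bar\Phi(x_2)$. Therefore $x_2$ is the only point where $\bar\Phi$ attains its minimum over $[s_1,L_1]$, and the same construction continues the flow through $x_2$.
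\end{proof}

We next define the function that decides stability. Let $(t_0,t_*)$ be a maximal interval on which the background flow is subsonic, so that $t_*$ is a sonic point or $t_*=L_1$. Put
\[
a=1+\frac1{(\gamma-1)\bar M^2},\qquad q=\frac{\bar u}{1-\bar M^2},\qquad \omega=\frac1{R^2\bar u}.
\]
For $\mu\geq0$ let $(\psi,W)$ be the Lipschitz solution on $[t_0,t_*]$ of
\begin{equation}\label{adj}
\psi'=-\mu qW,\qquad W'=-\omega\psi,\qquad\psi(t_*)=1,\qquad W(t_*)=0 .
\end{equation}
If $t_0=s_i$ is a shock, set
\begin{equation}\label{Ddef}
D_i(\mu)=\nu_i\,\mu W(t_0)+\kappa_i\Big(a(t_*)+\mu\int_{t_0}^{t_*}aqW\,dt\Big).
\end{equation}

\begin{lemma}\label{lem-D}
Problem \eqref{adj} has a unique Lipschitz solution, and $\psi\geq1$, $W>0$ on $[t_0,t_*)$. If $\kappa_i>0$, then $D_i>0$ on $[0,\infty)$. If $\kappa_i\leq0$, then $D_i$ has exactly one zero $\mu_i$ in $[0,\infty)$, and $\mu_i=0$ if and only if $\kappa_i=0$.
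\end{lemma}

\begin{proof}
The problem is equivalent to the Volterra equation
\[
\psi(t)=1+\mu\int_t^{t_*}q(\tau)\int_\tau^{t_*}\omega\psi\,d\tau'\,d\tau .
\]
Since $(t_*-t)q(t)$ is bounded, it has a unique continuous solution, which is an entire power series in $\mu$ with nonnegative coefficients. So $\psi\geq1$ and $W>0$, both are nondecreasing in $\mu$, and $qW$ is bounded. This settles the cases $\kappa_i\geq0$.

Let $\kappa_i<0$. Then $D_i(0)<0$, and for $\mu>0$
\[
\frac{D_i(\mu)}{\mu W(t_0)}=\nu_i+\kappa_iH(\mu),\qquad H(\mu)=\frac{a(t_*)}{\mu W(t_0)}+\int_{t_0}^{t_*}aq\frac{W}{W(t_0)}\,dt .
\]
Let $(\tilde\psi,\tilde W)$ correspond to $\tilde\mu>\mu$. The function $W\tilde\psi-\tilde W\psi$ vanishes at $t_*$ and has derivative $(\mu-\tilde\mu)qW\tilde W<0$, so it is positive. Thus $\tilde W/W$ decreases in $t$, and $W(t)/W(t_0)$ decreases in $\mu$. Moreover $\psi(\tau)\geq\mu(t-\tau)W(t)\inf q$ for $\tau<t$. Integrating in $\tau$ gives $W(t)/W(t_0)\leq C\mu^{-1}(t-t_0)^{-2}$. By dominated convergence, $H$ decreases continuously and strictly from $+\infty$ to $0$.
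\end{proof}

We now formulate the perturbed problem. The potential $\Phi$ may depend on all variables. The boundary conditions are
\begin{equation}\label{bc}
\begin{cases}
U\text{ is given at }x=L_0,&\text{if }\bar M(L_0)>1,\\
B,\ S\text{ and the direction }w/u\text{ are given at }x=L_0,&\text{if }\bar M(L_0)<1,\\
\text{the pressure variable }P\text{ is given at }x=L_1,&\text{if }\bar M(L_1)<1 .
\end{cases}
\end{equation}
Nothing is prescribed at a supersonic exit. Let $\mathfrak g$ denote the difference between the data in \eqref{bc} and their background values.

We look for fronts $x=s_i+\xi_i(y)$, $1\leq i\leq N$, and solutions $U_i$ of \eqref{euler} in
\[
\Omega_i=\{s_i+\xi_i(y)<x<s_{i+1}+\xi_{i+1}(y)\},\qquad 0\leq i\leq N,
\]
where $\xi_0=\xi_{N+1}=0$. On each front, with $\bn=\p_x-R^{-2}\nabla\xi_i$, we require the Rankine--Hugoniot and entropy conditions
\begin{equation}\label{rh}
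[\rho\bu\cdot\bn]=0,\qquad[\rho(\bu\cdot\bn)\bu+p\bn]=0,\qquad[B]=0,\qquad[p]>0 .
\end{equation}
Consider the following two conditions on the background flow.
\begin{itemize}
\item[(A)] $\bar M'>0$ at every sonic point.
\item[(B)] $D_i(\mu)\neq0$ for $1\leq i\leq N$ and every eigenvalue $\mu\geq0$ of $-\Delta$ on $\Sigma$.
\end{itemize}
Our main results say that they characterize structural stability.

\begin{theorem}\label{thm1}
Assume {\rm(A)} and {\rm(B)}, and let $m>\frac n2+2$ be an integer. There are positive constants $\epsilon_0,\delta_*,C$, depending only on $m$, the nozzle and the background flow, such that if
\[
\epsilon:=\|\Phi-\bar\Phi\|_{H^{m+N+1}(\Omega)}+\|\mathfrak g\|_{H^{m+N}(\Sigma)}\leq\epsilon_0,
\]
then problem \eqref{euler}, \eqref{bc}, \eqref{rh} has a solution with the following properties.

{\rm(i)} It satisfies
\begin{equation}\label{main-est}
\sum_{i=1}^N\|\xi_i\|_{H^{m+1}(\Sigma)}+\sum_{i=0}^N\|U_i-\bar U_i\|_{H^m(\Omega_i)}\leq C\epsilon,
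\end{equation}
and it is the only solution for which the left side is at most $\delta_*$.

{\rm(ii)} Its sonic set consists of one graph $x=x_*+\varsigma(y)$ for each sonic point $x_*$ of the background flow, and $\|\varsigma\|_{C^2(\Sigma)}\leq C\epsilon$.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose that {\rm(A)} or {\rm(B)} fails. Then there is $\Theta\in C^\infty(\bar\Omega)$ with the following property. There is no sequence $\epsilon_k\downarrow0$ for which problem \eqref{euler}, \eqref{bc}, \eqref{rh}, with $\Phi=\bar\Phi+\epsilon_k\Theta$ and $\mathfrak g=0$, has solutions satisfying
\begin{equation}\label{lip}
\sum_{i=1}^N\|\xi_i\|_{W^{1,\infty}(\Sigma)}+\sum_{i=0}^N\|U_i-\bar U_i\|_{W^{1,\infty}(\Omega_i)}=O(\epsilon_k).
\end{equation}
\end{theorem}

Lemma \ref{lem-D} gives a sufficient condition that does not involve the cross section.

\begin{corollary}\label{cor}
If $\bar M'>0$ at every sonic point and on the upstream side of every shock, then the conclusions of Theorem \ref{thm1} hold for every $\Sigma$.
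\end{corollary}

\begin{remark}
Corollary \ref{cor} applies to the flows of Lemma \ref{lem-1d}. It also applies to the whole Courant--Friedrichs pattern, with a subsonic entrance, a choked throat, a shock in the divergent part and a given exit pressure. The shock strengths, the length of the nozzle and the size of the force are arbitrary. In a flat nozzle the condition at a shock is just $\bar\Phi'(s_i)>0$, whereas \cite{WY,WZZ} assume $\bar\Phi'>0$ throughout the nozzle.
\end{remark}

\begin{remark}\label{rem-scope}
If the data are invariant under isometric reflections of $\Sigma$, then by uniqueness so is the solution, and it satisfies the slip condition on the mirrors. This covers rectangular nozzles, plane sectors and hemispherical shells, provided that the reflected data have the stated regularity. We do not treat other lateral walls, degenerate sonic points or time dependent perturbations. Our data are more regular than those in \cite{WY,WZZ}, which concern the isentropic system. Theorem \ref{thm2} rules out the estimate \eqref{main-est}; it does not exclude solutions at a larger distance from the background flow.
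\end{remark}

We do not split the Euler system into acoustic and transport parts. Instead we add to it a large multiple of the pressure perturbation, cut off to the strictly subsonic region. Under (A), the new system and the systems for its derivatives are symmetric positive in the sense of Friedrichs \cite{Fr}, from the shock through the sonic surface. The pressure gains half a derivative on the support of the added term. This lets us remove that term and determine the shock by a Fredholm argument, and the kernel is computed exactly by \eqref{Ddef}.

Several ingredients come from earlier work. Positive acceleration is the source of the estimates at a sonic line in \cite{Kuz,WX2d,WX3d}, and the improvement under differentiation is the analogue of the red-shift estimate at a black hole horizon, as in \cite{War}. A large zeroth order term is added and removed in \cite{WY} for a scalar elliptic equation. The second order equation for the pressure is used in \cite{LXuY}, and the kernel is studied by separation of variables in \cite{LXuY,WXcyl}. Friedrichs' theory is applied to the whole first order Euler system, with a different multiplier, in \cite{WYspiral}. That paper also deduces nonlinear instability from linear unsolvability, as we do for Theorem \ref{thm2}.

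Section 2 cuts the flow into blocks and reduces each block to a problem in a fixed domain. Section 3 sets up the iteration and solves the linear system. The two theorems are proved in Section 4.

\section{Reformulation of the problem}

Put $\bD=Ru\p_x+\nabla_w$. For Lipschitz solutions, \eqref{euler} is equivalent to
\begin{equation}\label{sym}
\begin{cases}
\bD P+R\p_xu+\dv w=-dR'u,\\
c^{-2}\bD u+R\p_xP=c^{-2}(R\p_x\Phi+R'|w|^2),\\
c^{-2}\bD w+\nabla P=c^{-2}(\nabla\Phi-R'uw),\\
\bD S=0 .
\end{cases}
\end{equation}
We write its left side as $\cA_0(x,U)\p_xU+\cA(U)\cdot\nabla U$. The coefficients are symmetric, and $\cA_0$ is positive definite when $u>c$.

The flow will be constructed piece by piece, starting at the entrance. A \emph{block} is a piece $\bar U=\bar U_i$ together with an interval $I=(t_0,t_1)$. Here $t_0=s_i$, and either $\bar U_i$ is defined and supersonic at $t_1$, or $i=N$ and $t_1=L_1$. The block is \emph{regular} if $\bar M'>0$ at its sonic points and, when $i\geq1$, $D_i$ does not vanish on the spectrum of $-\Delta$. A regular block is supersonic throughout, or subsonic throughout, or passes from subsonic to supersonic at a single point $t_*$.

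We fix a block, drop the index $i$, and put $Q=I\times\Sigma$. If $t_0$ is a shock, the upstream flow $U^-$ is regarded as given on $Q^-=\{|x-t_0|<\delta_0\}$, and we write $V^-=U^--\bar U^-$ with $\bar U^-=\bar U_{i-1}$. If $t_0$ is the entrance, we set $\xi=0$ and $V^-=0$.

We first linearize \eqref{sym} at $\bar U$, writing $t$ for $x$. Let $V=(\pi,v,w,\sigma)$ and $\Theta$ be the variations of $U$ and $\Phi$, and put
\[
\alpha=1-\bar M^{-2},\qquad\beta=\bar uv+\bar c^2\pi .
\]
The background flow satisfies $\bar P'=-\bar u'/\bar u-dR'/R$, $\bar u\bar u'+\bar c^2\bar P'=\bar\Phi'$ and $(\bar c^2)'=(\gamma-1)\bar c^2\bar P'$. With these identities the linearized system becomes
\begin{equation}\label{lin}
\begin{aligned}
&R\bar u\,\p_t\big(\alpha\pi+\bar u^{-2}\beta\big)+\dv w=0,&\qquad&\p_t\beta+\bar c^2\bar P'\sigma=\p_t\Theta,\\
&\bar u\,\p_t(Rw)+\bar c^2\nabla\pi=\nabla\Theta,&&\p_t\sigma=0 .
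\end{aligned}
\end{equation}
The variations of $\frac12|\bu|^2+\frac{c^2}{\gamma-1}$ and of $\log(\rho u)$ are
\begin{equation}\label{zb}
b=\beta+\frac{\bar c^2\sigma}{\gamma-1},\qquad z=\pi-\sigma+\frac v{\bar u}=\alpha\pi-a\sigma+\frac b{\bar u^2},
\end{equation}
and \eqref{lin} implies
\begin{equation}\label{zb-eq}
\p_tb=\p_t\Theta,\qquad R\bar u\,\p_tz+\dv w=0 .
\end{equation}
We shall use the unknown
\[
Z=(\pi,Z_\flat),\qquad Z_\flat=(\beta,w,\sigma),
\]
and we define the invertible matrix $T(t)$ by $V=TZ$.

To fix the domain we use, as in \cite{WY}, the map
\[
\Psi(t,y)=\big(t+\zeta(t)\xi(y),y\big),\qquad\zeta(t)=\frac{t_1-t}{t_1-t_0}.
\]
It transforms $\p_x$ and $\nabla$ into $\p_x^\xi=(1+\zeta'\xi)^{-1}\p_t$ and $\nabla^\xi=\nabla-\zeta\nabla\xi\,\p_x^\xi$. In the nonlinear problem $Z$ is defined by
\[
TZ=(U-\bar U)\circ\Psi .
\]
Subtracting $\bar U$ before changing variables, in the spirit of Alinhac's good unknown \cite{Al}, keeps terms linear in $\xi$ out of the interior equations.

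Given $(\hat Z,\hat\xi)$, evaluate $\cA_0$ and $\cA$ at $x=t+\zeta\hat\xi$ and $U=\bar U(x)+T\hat Z$, and define
\begin{equation}\label{Ldef}
\begin{aligned}
\cL[\hat Z,\hat\xi]Z&=T^\top\cA_0T\,\p_x^{\hat\xi}Z+T^\top\cA T\cdot\nabla^{\hat\xi}Z+\cC(t)Z\\
&=:G_0\p_tZ+G\cdot\nabla Z+\cC Z .
\end{aligned}
\end{equation}
The coefficients $G_0,G$ are symmetric. The matrix $\cC$ is chosen so that $\bar\cL=\cL[0,0]$ is $T^\top$ times the linearization of \eqref{sym} with $\Theta=0$. By \eqref{lin},
\begin{equation}\label{Lbar}
\bar\cL Z=\begin{pmatrix}
R\bar u\alpha\,\p_t\pi+R\bar u\alpha'\pi+\dv w-2R\bar u'\bar u^{-2}\beta-R\bar c^2\bar P'\bar u^{-1}\sigma\\
R\bar u^{-1}\bar c^{-2}(\p_t\beta+\bar c^2\bar P'\sigma)\\
\bar u\bar c^{-2}\p_t(Rw)+\nabla\pi\\
R\bar u\,\p_t\sigma
\end{pmatrix}.
\end{equation}
Its principal coefficients are $\bar G_0=R\operatorname{diag}(\bar u\alpha,\bar u^{-1}\bar c^{-2},\bar u\bar c^{-2},\bar u)$ and a tensor $\bar G$ which is independent of $t$ and parallel on $\Sigma$. System \eqref{sym} now takes the form
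\begin{equation}\label{nl}
\cL[Z,\xi]Z=F\big(t;Z,\xi,\nabla\xi;(\p_x,\nabla)(\Phi-\bar\Phi)\circ\Psi\big)\quad\text{in }Q .
\end{equation}

We turn to the boundary conditions. If the normal upstream velocity is supersonic, \eqref{rh} determines the downstream state uniquely, as a smooth function of $U^-$ and $R^{-1}\nabla\xi$. When $U^-=\bar U^-$, this state satisfies, at $x=t_0+\xi$,
\begin{gather*}
R^d\rho\big(u-R^{-1}w\cdot\nabla\xi\big)=J,\qquad\frac{|\bu|^2}2+\frac{c^2}{\gamma-1}=\bar B+\bar\Phi,\\
S=\bar S^-+\mathfrak s\big(\bar M^-(1+R^{-2}|\nabla\xi|^2)^{-1/2}\big),\qquad Rw=(\bar u^--u)\nabla\xi .
\end{gather*}
The first two relations are also satisfied by $\bar U$, for every $x$. So to first order in $\xi$,
\begin{equation}\label{linrh}
z=b=0,\qquad\sigma=\kappa\xi,\qquad Rw=\nu\nabla\xi\qquad\text{at }t=t_0 .
\end{equation}
By \eqref{zb}, this says that $Z(t_0)=\cN\xi$, where
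\[
\cN\xi=(\cN_\pi\xi,\cN_\flat\xi)=\Big(\frac{\kappa a}\alpha\xi,\ -\frac{\kappa\bar c^2}{\gamma-1}\xi,\ \frac\nu R\nabla\xi,\ \kappa\xi\Big)\Big|_{t=t_0}.
\]

Define the \emph{incoming components} $Z_\inc$ as follows. At $t_0$ they are $Z$ if $\bar M(t_0)>1$ and $Z_\flat$ if $\bar M(t_0)<1$. At $t_1$ they are $\pi$ if $\bar M(t_1)<1$, and there are none if $\bar M(t_1)>1$. At a subsonic entrance, the linearization of \eqref{bc} prescribes $b$, $\sigma$ and $w$, that is, $Z_\flat$. Hence \eqref{bc} and \eqref{rh} become
\begin{equation}\label{nlbc}
\begin{cases}
Z(t_0)=\cN\xi+g_0\big(\xi,\nabla\xi;V^-\circ\Psi\big)&\text{if }t_0\text{ is a shock},\\
Z_\inc(t_0)=g_0\big(Z(t_0);\mathfrak g,\Phi-\bar\Phi\big)&\text{if }t_0\text{ is the entrance},\\
Z_\inc(t_1)=g_1,
\end{cases}
\end{equation}
where $g_1$ is the exit component of $\mathfrak g$. In the functions $F$ and $g_0$, the arguments after the last semicolon are the data. Since $\bar U$ solves \eqref{sym} for every $x$, and the linear terms have been moved into $\cL$ and $\cN$, we have
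\begin{equation}\label{quad}
\begin{gathered}
F\text{ and }g_0\text{ are smooth, and they vanish at the origin}\\
\text{together with their first derivatives in }(Z,\xi,\nabla\xi).
\end{gathered}
\end{equation}

We write $\|\cdot\|_s$ for the norm of $H^s(Q)$, and $|\cdot|_s$ for the $H^s$ norm of a function on $\Sigma$ or of a trace on $\p Q$. Let
\[
X^r=\{Z\in H^r(Q):Z|_{\p Q}\in H^r(\p Q)\},\qquad\|Z\|_{X^r}=\|Z\|_r+|Z|_r .
\]
Theorem \ref{thm1} will be deduced from the following result for one block.

\begin{theorem}\label{thm-block}
Let the block be regular and let $m>\frac n2+2$ be an integer. There are $\epsilon_1,\delta_1,C>0$ such that if
\[
\epsilon':=\|\Phi-\bar\Phi\|_{H^{m+1}(\Omega)}+|\mathfrak g|_m+\|V^-\|_{H^{m+1}(Q^-)}\leq\epsilon_1,
\]
then \eqref{nl}, \eqref{nlbc} has a solution with $\|Z\|_{X^m}+|\xi|_{m+1}\leq C\epsilon'$. It is the only solution with $\|Z\|_m+|\xi|_{m+1}\leq\delta_1$.
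\end{theorem}

\section{Iteration scheme and the linear system}

\subsection{Iteration scheme}
Let
\[
\cV_\delta=\{(Z,\xi):\|Z\|_{X^m}+|\xi|_{m+1}\leq\delta\},
\]
with $\xi=0$ if $t_0$ is the entrance. Given $(\hat Z,\hat\xi)\in\cV_\delta$, put $\cL=\cL[\hat Z,\hat\xi]$ and evaluate $F$ and $g_0$ at $(\hat Z,\hat\xi)$. The next iterate is the solution $(Z,\xi)$ of
\begin{equation}\label{LP}
\begin{cases}
\cL Z=F\quad\text{in }Q,\\
Z(t_0)=\cN\xi+g_0\ \text{ at a shock},\qquad Z_\inc(t_0)=g_0\ \text{ at the entrance},\\
Z_\inc(t_1)=g_1 .
\end{cases}
\end{equation}

In the rest of this section we solve \eqref{LP} for arbitrary $F,g_0,g_1$. We fix a regular block and an integer $r>\frac n2+1$, and assume that $\|\hat Z\|_r+|\hat\xi|_{r+1}\leq\delta$ with $\delta$ small. Then
\begin{equation}\label{small}
\|G_0-\bar G_0\|_r+\|G-\bar G\|_r\leq C\delta,
\end{equation}
and the same bound holds in $C^1(\bar Q)$. We use freely the trace theorem, the usual commutator and composition estimates, and the inequality $\|fh\|_s\leq C\|f\|_l\|h\|_s$ for $l>\frac n2$ and $0\leq s\leq l$.

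\subsection{A symmetric positive system}
Let $\Pi Z=(\pi,0)$. We study the penalized operator
\[
\cL_K=\cL+K\chi(t)\Pi,
\]
and write $\bar\cL_K$ when $\cL=\bar\cL$. We need the following classical result \cite{Fr,LP,Rauch}. Consider a first order operator $\mathcal M$ with smooth coefficients and symmetric principal part on a compact manifold with noncharacteristic boundary. Impose a smooth boundary subspace which is maximal nonnegative for the outward boundary matrix. Then for each integer $l\geq1$ and all large $\tau$, the problem $(\mathcal M+\tau)Z=h\in H^l$ has a solution $Z\in H^l$ satisfying the boundary condition.

\begin{lemma}\label{lem-pos}
There are a constant $K$ and a smooth function $\chi\geq0$ on $\bar I$, with $\bar M<1$ on $\operatorname{supp}\chi$, such that the following holds for small $\delta$. Every $Z\in H^1(Q)$ satisfies
\begin{equation}\label{L2}
\|Z\|_0\leq C\big(\|\cL_KZ\|_0+|Z_\inc|_0\big).
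\end{equation}
For $h\in H^r(Q)$ and $k\in H^r(\p Q)$, the problem $\cL_KZ=h$, $Z_\inc=k$ has a unique solution in $X^r$, and
\begin{equation}\label{Hr}
\|Z\|_{X^r}\leq C\big(\|h\|_r+|k|_r\big).
\end{equation}
\end{lemma}

\begin{proof}
We use only the symmetry of $G_0,G$ and the bound \eqref{small}.

\emph{Step 1: Positivity.} We choose $\lambda,\chi,K$ so that the matrices
\[
E_j=\lambda\bar G_0+(2j-1)\bar G_0'+\cC+\cC^\top+2K\chi\Pi,\qquad0\leq j\leq r,
\]
are positive definite on $\bar I$. By \eqref{Lbar}, the $\pi\pi$ entry of $E_j$ is
\[
\lambda R\bar u\alpha+e_j+2K\chi,\qquad e_j=(2j-1)(R\bar u\alpha)'+2R\bar u\alpha' .
\]
The $\flat\flat$ block is at least $\lambda/C-C$, and the mixed entries do not depend on $\lambda$ or $K$. So, given $c_0>0$, for all large $\lambda$ we have $E_j\geq c_0/2$ wherever the $\pi\pi$ entry is at least $c_0$.

Suppose that the block has a sonic point $t_*$. There $\alpha=0$ and $\alpha'>0$, so
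\[
e_j(t_*)=(2j+1)(R\bar u\alpha')(t_*)>0 .
\]
Fix $c_0>0$ such that all $e_j\geq2c_0$ near $t_*$. Take $\lambda$ large enough for the preceding statement, and so that $\lambda R\bar u\alpha+e_j\geq2c_0$ on $[t_*,t_1]$. Then $\lambda R\bar u\alpha+e_j\geq c_0$ on $[t_2,t_1]$ for some $t_2<t_*$. Let $\chi=1$ on $[t_0,t_2]$ with support in $[t_0,t_*)$, and finally take $K$ large. For a subsonic block take $\chi=1$, and for a supersonic block take $\chi=0$, with $c_0=1$ in both cases.

The outward boundary matrices are $-G_0(t_0)$ and $G_0(t_1)$. For $\bar\cL$ they are diagonal, negative on the incoming components and positive on the others. Hence for small $\delta$ the boundary is noncharacteristic, the subspace $\{Y_\inc=0\}$ is maximal nonnegative, and the boundary form is at least $|Y|^2/C-C|Y_\inc|^2$. Multiplying by $2e^{-\lambda t}Y$ and integrating by parts, we get
\begin{equation}\label{basic}
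\|Y\|_0+|Y|_0\leq C\big(\|(\cL_K+j\bar G_0'+\tau)Y\|_0+|Y_\inc|_0\big),\qquad0\leq j\leq r,
\end{equation}
with $C$ independent of $\tau\geq0$. This contains \eqref{L2}. It also holds if $Y$ carries additional tensor indices. By Friedrichs' mollifier lemma, it remains valid whenever $Y$, $\cL_KY$ and the trace of $Y$ are in $L^2$. Here one mollifies in $y$ near the noncharacteristic boundary and in all variables in the interior.

\emph{Step 2: Higher derivatives.} Let $Z\in X^r$ satisfy $(\cL_K+\tau)Z=h\in H^r(Q)$ and $Z_\inc=k$. Denote by $\mathcal E$ any quantity bounded by
\[
C\delta\|Z\|_r+C_\tau\big(\|Z\|_{r-1/4}+\|h\|_r+|k|_r\big),
\]
where $C$ is independent of $\tau$ and $C_\tau$ is bounded for bounded $\tau$. Put $Y_j=\p_t^j\nabla^{r-j}Z$. The background coefficients are parallel on $\Sigma$, and $\bar G$ is independent of $t$. Curvature terms are of lower order. Therefore
\[
\|(\cL_K+j\bar G_0'+\tau)Y_j\|_0=\mathcal E .
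\]
Since $(Y_0)_\inc=\nabla^rk$, \eqref{basic} gives $\|Y_0\|_0+|Y_0|_0=\mathcal E$.

For $j\geq1$, apply $\p_t^{j-1}\nabla^{r-j}$ to the equation. This expresses $G_0Y_j$ as a linear function of $Y_{j-1}$, with Lipschitz coefficients, plus a remainder. The remainder consists of derivatives of $h$ and $Z$ of order at most $r-1$ with smooth coefficients, and of commutator terms bounded by $C\delta\|Z\|_r$ in $H^1(Q)$. Its trace therefore has $L^2$ norm $\mathcal E$. As $G_0$ is invertible near $\p Q$, induction on $j$ shows that the trace of $Y_j$ is in $L^2$ and $|Y_j|_0=\mathcal E$. Then \eqref{basic} gives $\|Y_j\|_0=\mathcal E$.

Thus $\|Z\|_{X^r}=\mathcal E$. We absorb $C\delta\|Z\|_r$, interpolate $\|Z\|_{r-1/4}$ between $\|Z\|_r$ and $\|Z\|_0$, and use \eqref{basic} for $Z$. This gives
\begin{equation}\label{apriori}
\|Z\|_{X^r}\leq C_\tau\big(\|h\|_r+|k|_r\big),
\end{equation}
under a smallness condition on $\delta$ that does not depend on $\tau$.

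\emph{Step 3: Existence.} Suppose first that the coefficients are smooth. For a large $\tau_1$ and smooth data, the classical result gives a solution in $H^{r+1}(Q)\subset X^r$, after subtracting an extension of $k$. By density and \eqref{apriori}, the problem with $\tau=\tau_1$ is solvable in $X^r$ for all data in $H^r$. Since \eqref{apriori} is uniform on $[0,\tau_1]$, finitely many Neumann series lead from $\tau_1$ to $\tau=0$. There the constant in \eqref{apriori} depends on the coefficients only through \eqref{small}. In general we approximate $G_0,G$ in $H^r$ by smooth symmetric coefficients and take a weak limit in $X^r$. Uniqueness follows from \eqref{L2}.
\end{proof}

Next we show that the pressure is more regular where the flow is subsonic. Assume that $\bar M(t_0)<1$. If the block is subsonic, put $\theta=1$ and $t_3=t_1$. Otherwise choose $t_3<t_*$ and a smooth function $\theta(t)$ which equals $1$ on $\operatorname{supp}\chi$ and vanishes near $[t_3,t_1]$. In both cases $\theta=1$ near $t_0$. The operator
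\[
\bar\cP=R^2(\bar c^2-\bar u^2)\p_t^2+\bar c^2\Delta
\]
is uniformly elliptic on $Q'=(t_0,t_3)\times\Sigma$. By the maximum principle and \cite[Chapter 2]{LM}, for real $s\geq2$ the two maps
\begin{equation}\label{iso}
\begin{aligned}
f&\mapsto\big(\bar\cP f,f(t_0),f(t_3)\big)\in H^{s-2}(Q')\times H^{s-1/2}(\Sigma)\times H^{s-1/2}(\Sigma),\\
f&\mapsto\big(\bar\cP f,\p_tf(t_0),f(t_3)\big)\in H^{s-2}(Q')\times H^{s-3/2}(\Sigma)\times H^{s-1/2}(\Sigma)
\end{aligned}
\end{equation}
are isomorphisms from $H^s(Q')$.

\begin{lemma}\label{lem-ell}
Let $Z\in X^r$ and $\cL_KZ=h\in H^r(Q)$. Then
\begin{equation}\label{peq}
\cP\pi=\ell(Z,h),
\end{equation}
where $\cP$ and $\ell$ are linear differential operators of orders two and one. The coefficients of $\cP-\bar\cP$ are $O(\delta)$ in $H^r(Q)$. Those of $\ell$ are within $C\delta$ in $H^{r-1}(Q)$ of the smooth coefficients obtained for $\bar\cL$. Moreover, for small $\delta$,
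\begin{equation}\label{gain}
\|\theta\pi\|_{r+1/2}\leq C\big(|\theta\pi|_r+\|Z\|_{r-1/2}+\|h\|_{r-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $R$, $c$ and $\bD$ are evaluated at the frozen state, and $\p_x,\nabla,\dv$ denote the operators transformed by $\hat\xi$. By \eqref{Ldef}, $V=TZ$ satisfies
\[
\bD\pi+R\p_xv+\dv w=f_1,\qquad\bD v+c^2R\p_x\pi=f_2,\qquad\bD w+c^2\nabla\pi=f_3 .
\]
The $f_j$ are linear in $(Z,h)$, with coefficients that are smooth functions of $(t,\hat Z,\hat\xi,\nabla\hat\xi)$. Apply $R\p_x$ to the second equation and $\dv$ to the third, add them, and subtract $\bD$ applied to the first. The second derivatives of $v$ and $w$ cancel. We obtain \eqref{peq}, where $\cP$ is the second order part of $c^2(R^2\p_x^2+\dv\nabla)-\bD^2$. The bounds on the coefficients follow from the composition estimates.

Consequently $\|\cP(\theta\pi)\|_{r-3/2}\leq C(\|Z\|_{r-1/2}+\|h\|_{r-1/2})$. For $s=r$ and $s=r+\frac12$, the operator $\cP-\bar\cP:H^s\to H^{s-2}$ has norm $O(\delta)$. So the first map in \eqref{iso}, with $\cP$ in place of $\bar\cP$, is an isomorphism for both values of $s$. The solution in $H^{r+1/2}(Q')$ with the data of $\theta\pi$ equals $\theta\pi$ by uniqueness in $H^r(Q')$. This proves \eqref{gain}.
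\end{proof}

\subsection{The linear system with a free shock}
The next identity explains the function $D$. Its first part does not require the block to be regular.

\begin{lemma}\label{lem-ker}
{\rm(i)} Let $(t_0,t_*)$ be a maximal subsonic interval that starts at a shock or at the entrance. Let $(Z,\xi)$ be a Lipschitz solution of \eqref{lin} on $[t_0,t_*]\times\Sigma$, where $\Theta$ is smooth and $\Theta(t_0)=0$. Suppose that $Z(t_0)=\cN\xi$ at a shock, that $Z_\flat(t_0)=0$ at the entrance, and that $\pi(t_*)=0$ if $t_*=L_1$. Let $-\Delta Y=\mu Y$ and write $f_Y=\int_\Sigma fY$. Then
\begin{equation}\label{identity}
\psi(t_0)z_Y(t_0)+D(\mu)\xi_Y=\frac{\Theta_Y(t_*)}{\bar u(t_*)^2}+\mu\int_{t_0}^{t_*}\frac{qW}{\bar c^2}\Theta_Y\,dt .
\end{equation}
At a shock the first term on the left is zero, and at the entrance the second is absent.

{\rm(ii)} On a regular block, problem \eqref{LP} with $\cL=\bar\cL$ and zero data has only the trivial Lipschitz solution.
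\end{lemma}

\begin{proof}
(i) By \eqref{lin}, \eqref{zb-eq} and the condition at $t_0$, we have $b=\Theta$, $\sigma=\kappa\xi$ and $Rw=\nabla\phi$, where
\[
\phi=\nu\xi+\int_{t_0}^t\frac{\Theta-\bar c^2\pi}{\bar u}\,dt' .
\]
At the entrance the terms containing $\xi$ are omitted. We eliminate $\pi$ by \eqref{zb}, using $\bar c^2/(\bar u\alpha)=-q$, and obtain on $[t_0,t_*)$
\begin{equation}\label{ode}
z_Y'=\mu\omega\phi_Y,\qquad\phi_Y'=q\big(z_Y+a\sigma_Y-\bar c^{-2}\Theta_Y\big).
\end{equation}
Together with \eqref{adj}, this gives
\[
(\psi z_Y+\mu W\phi_Y)'=\mu qW\big(a\sigma_Y-\bar c^{-2}\Theta_Y\big).
\]
At $t_*$ we have $\alpha\pi=0$: at a sonic point $\alpha=0$ and $\pi$ is bounded, and at the exit $\pi=0$. So $z_Y=-a\sigma_Y+\bar u^{-2}\Theta_Y$ there. Integration over $(t_0,t_*)$ yields \eqref{identity}.

(ii) Suppose that $\bar M(t_0)<1$. With $\Theta=0$, \eqref{identity} gives $z_Y(t_0)=0$ and $\xi_Y=0$ for every eigenfunction $Y$. Hence $\xi=0$ and $\sigma=0$, and \eqref{ode} has zero initial data. So $z=0$, and then $\pi=0$, on $[t_0,t_*)$. In particular $\chi\pi=0$, which is also true for a supersonic block. Thus $\bar\cL_KZ=0$ and $Z_\inc=0$, and \eqref{L2} gives $Z=0$ on the whole block.
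\end{proof}

\begin{proposition}\label{prop}
If $\delta$ is small, then for all $F\in H^r(Q)$ and $g_0,g_1\in H^r(\Sigma)$, problem \eqref{LP} has a unique solution in $X^r\times H^{r+1}(\Sigma)$, and
\begin{equation}\label{LPest}
\|Z\|_{X^r}+|\xi|_{r+1}\leq C\big(\|F\|_r+|g_0|_r+|g_1|_r\big).
\end{equation}
\end{proposition}

\begin{proof}
For a supersonic block $\cL_K=\cL$, and this is Lemma \ref{lem-pos}. We give the proof when $t_0$ is a shock, and return to a subsonic entrance at the end.

\emph{Step 1: Reduction.} For $(h,\xi)\in H^r(Q)\times H^{r+1}(\Sigma)$, let $Z=Z[h,\xi]\in X^r$ solve
\[
\cL_KZ=h,\qquad Z_\flat(t_0)=\cN_\flat\xi,\qquad Z_\inc(t_1)=0 .
\]
Define the bounded operator
\begin{gather*}
\cT:H^r(Q)\times H^{r+1}(\Sigma)\to H^r(Q)\times H^r(\Sigma),\\
\cT(h,\xi)=\big(h-K\chi\Pi Z,\ \pi(t_0)-\cN_\pi\xi\big).
\end{gather*}
Let $Z^0$ solve $\cL_KZ^0=0$, $Z^0_\flat(t_0)=(g_0)_\flat$, $Z^0_\inc(t_1)=g_1$. Every solution of \eqref{LP} has the form $Z=Z^0+Z[h,\xi]$, with $h=\cL_KZ$. Conversely, this function and $\xi$ solve \eqref{LP} exactly when
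\[
\cT(h,\xi)=\big(F+K\chi\Pi Z^0,\ (g_0)_\pi-\pi^0(t_0)\big).
\]
It suffices to show that $\cT$ has a uniformly bounded inverse. Let $\bar\cT$ be the operator corresponding to $\bar\cL$.

\emph{Step 2: $\bar\cT$ is invertible.} It is injective by Lemma \ref{lem-ker}(ii). Let $\bar\cT(h,\xi)=(f_1,f_2)$. Then $|\theta\pi|_r\leq|f_2|_r+C|\xi|_r$, so \eqref{gain} gives
\[
\|\theta\pi\|_{r+1/2}\leq C(|f_2|_r+\Lambda),\qquad\Lambda=|\xi|_r+\|Z\|_{r-1/2}+\|h\|_{r-1/2}.
\]
Also $\|h\|_r\leq\|f_1\|_r+C\|\theta\pi\|_r$. At $t_0$ we have $\dv w=\nu R^{-1}\Delta\xi$. The first row of \eqref{Lbar} and the trace theorem give
\[
|\Delta\xi|_{r-1}\leq C\big(|\p_t\pi(t_0)|_{r-1}+|Z|_{r-1}+|h|_{r-1}\big)\leq C\big(\|\theta\pi\|_{r+1/2}+\Lambda\big).
\]
Altogether,
\[
\|h\|_r+|\xi|_{r+1}\leq C\big(\|f_1\|_r+|f_2|_r+\Lambda\big).
\]
By \eqref{Hr} and Rellich's theorem, $\Lambda$ is the norm of a compact operator applied to $(h,\xi)$. Hence $\bar\cT$ has closed range.

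The coefficients of $\bar\cL_K$ and $\cN$ do not depend on $y$. The operators $\nabla$ and $\dv$ intertwine the Laplacian on functions with the Hodge Laplacian on vector fields. So $\bar\cT$ preserves the subspace on which all components lie in the eigenspaces of these Laplacians for one eigenvalue. There $\xi$ ranges over a finite dimensional space, and $(h,\xi)\mapsto\chi\pi\in H^r(Q)$ is compact by \eqref{Hr} and \eqref{gain}. The restriction of $\bar\cT$ is therefore an injective compact perturbation of the identity, and so it is onto. The sum of these subspaces is dense. Thus $\bar\cT$ is onto.

\emph{Step 3: $\cT$ is close to $\bar\cT$ in norm.} Let $\|h\|_r+|\xi|_{r+1}\leq1$, and let $Z$ and $\bar Z$ be the functions $Z[h,\xi]$ for $\cL$ and $\bar\cL$. They are bounded in $X^r$, and $\theta\pi,\theta\bar\pi$ are bounded in $H^{r+1/2}(Q)$. Their difference satisfies
\begin{equation}\label{diff}
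\bar\cL_K(Z-\bar Z)=(\bar\cL-\cL)Z,\qquad(Z-\bar Z)_\inc=0 .
\end{equation}
By \eqref{L2}, $\|Z-\bar Z\|_0\leq C\delta$. Interpolation gives
\[
\|Z-\bar Z\|_{r-1/2}\leq C\delta^{1/(2r)} .
\]

Put $f=\theta(\pi-\bar\pi)$, so that $f(t_3)=0$. Subtracting the equations \eqref{peq} for $Z$ and $\bar Z$, we find
\[
\|\bar\cP f\|_{r-3/2}\leq C\delta\big(\|\theta\pi\|_{r+1/2}+\|Z\|_r+\|h\|_r\big)+C\|Z-\bar Z\|_{r-1/2}\leq C\delta^{1/(2r)} .
\]
Next, $|\nabla Z(t_0)|_{r-1}\leq C$, and then $|\p_tZ(t_0)|_{r-1}\leq C$ by the equation. So the trace at $t_0$ of the right side of \eqref{diff} is $O(\delta)$ in $H^{r-1}(\Sigma)$. Since $Z_\flat=\bar Z_\flat$ at $t_0$, the divergence term drops out of the first row of \eqref{diff} there. Therefore
\[
|\p_tf(t_0)|_{r-1}\leq C\delta+C\|Z-\bar Z\|_{r-1/2}\leq C\delta^{1/(2r)} .
\]
The second isomorphism in \eqref{iso} now gives $\|f\|_{r+1/2}\leq C\delta^{1/(2r)}$.

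The only nonzero components of $(\cT-\bar\cT)(h,\xi)$ are $-K\chi f$ and $f(t_0)$. Hence $\|\cT-\bar\cT\|\leq C\delta^{1/(2r)}$, and $\cT$ has a uniformly bounded inverse for small $\delta$.

At a subsonic entrance, delete $\xi$ and the second component of $\cT$. Then $\bar\cT$ is itself an injective compact perturbation of the identity, and Steps 1 and 3 are unchanged.
\end{proof}

\section{A priori estimates and proofs of main results}

\begin{proof}[Proof of Theorem \ref{thm-block}]
Let $(\hat Z,\hat\xi)\in\cV_\delta$ with $\delta$ small. Composition with the corresponding map $\Psi$, or with its inverse, is uniformly bounded on $H^l$ for $0\leq l\leq m+1$. With the trace theorem, this shows that the data arguments of $F$ are $O(\epsilon')$ in $H^m(Q)$, and those of $g_0$ are $O(\epsilon')$ in $H^m(\Sigma)$. By \eqref{quad} and Proposition \ref{prop} with $r=m$, the next iterate satisfies
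\[
\|Z\|_{X^m}+|\xi|_{m+1}\leq C_1(\delta^2+\epsilon').
\]
So the iteration maps $\cV_\delta$ into itself if $\delta=2C_1\epsilon'$ and $\epsilon'$ is small.

We estimate differences one order lower. Let $(\hat Z^j,\hat\xi^j)$, $j=1,2$, have images $(Z^j,\xi^j)$. Write $\cL^j,F^j,g_0^j,\Psi^j$ for the corresponding objects, and put
\[
\hat\Gamma=\|\hat Z^1-\hat Z^2\|_{X^{m-1}}+|\hat\xi^1-\hat\xi^2|_m .
\]
The difference of the images solves \eqref{LP} for $\cL^1$, with data
\[
F^1-F^2-(\cL^1-\cL^2)Z^2,\qquad g_0^1-g_0^2,\qquad0 .
\]
We have $\|(\cL^1-\cL^2)Z^2\|_{m-1}\leq C\hat\Gamma\|Z^2\|_m$. For the data arguments we use
\[
f\circ\Psi^1-f\circ\Psi^2=\zeta(\hat\xi^1-\hat\xi^2)\int_0^1(\p_xf)\circ\Psi_\tau\,d\tau,
\]
where $\Psi_\tau$ corresponds to $\tau\hat\xi^1+(1-\tau)\hat\xi^2$. For $f=(\p_x,\nabla)(\Phi-\bar\Phi)$, this is $O(\epsilon'\hat\Gamma)$ in $H^{m-1}(Q)$. For $f=V^-$, its trace at $t_0$ is $O(\epsilon'\hat\Gamma)$ in $H^{m-1}(\Sigma)$. By \eqref{quad} and Proposition \ref{prop} with $r=m-1$,
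\begin{equation}\label{contr}
\|Z^1-Z^2\|_{X^{m-1}}+|\xi^1-\xi^2|_m\leq C(\delta+\epsilon')\hat\Gamma .
\end{equation}
The set $\cV_\delta$ is closed in $X^{m-1}\times H^m(\Sigma)$ by weak compactness. So the iteration has a fixed point, which is the required solution.

The proof of \eqref{contr} uses only that the four pairs have size at most $\delta$ in $H^m(Q)\times H^{m+1}(\Sigma)$, because $|Z|_{m-1}\leq C\|Z\|_m$. Applied to two solutions of size at most a small fixed $\delta_1$, it gives uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Under (A) and (B) every block is regular. For $i=0,1,\dots,N$ in turn, apply Theorem \ref{thm-block} with $m+N-i$ in place of $m$. We use the interval $(s_i,s_{i+1}+\delta_0)$ if $i<N$, and $(s_N,L_1)$ if $i=N$. For $i\geq1$ the upstream flow is the solution $U_{i-1}$ from the previous step. It is defined for $|x-s_i|<\delta_0$, and it is within $C\epsilon$ of $\bar U_{i-1}$ in $H^{m+N-i+1}$, as required. Restricting each $U_i$ to $\Omega_i$, we obtain a solution that satisfies \eqref{main-est}.

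Let $(\tilde U_i,\tilde\xi_i)$ be another solution, of size at most $\delta_*$. We show by induction on $i$ that $\tilde\xi_i=\xi_i$, and that $\tilde U_i$ agrees on its domain with the unrestricted $U_i$. By the induction hypothesis, the two flows solve the same problem \eqref{nl}, \eqref{nlbc} on the block $(s_i,s_{i+1}-\delta_0)$, or on $(s_N,L_1)$ if $i=N$. For small $\delta_*$ and $\epsilon_0$ they coincide there by Theorem \ref{thm-block}.

If $i<N$, it remains to consider the region
\[
s_{i+1}-\delta_0\leq x\leq s_{i+1}+\tilde\xi_{i+1}(y).
\]
There both flows are $C^1$ solutions of \eqref{sym}, and they agree on the left boundary. The matrix $\cA_0$ is positive definite, and so is the outward boundary matrix $\cA_0-\cA\cdot\nabla\tilde\xi_{i+1}$ on the right boundary. The energy identity for the difference, with weight $e^{-\lambda x}$ and $\lambda$ large, shows that the two flows coincide. This proves (i).

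Since $m>\frac n2+2$, the function $|\bu|^2/c^2$ is within $C\epsilon$ of $\bar M^2$ in $C^2(\bar\Omega_i)$. The zeros of $\bar M^2-1$ are simple and lie away from the ends of each piece. So (ii) follows from the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Theta$ be smooth and vanish near $x=L_0$, and suppose that solutions satisfying \eqref{lip} exist. Pull $U_i-\bar U_i$ back to $(s_i,s_{i+1})\times\Sigma$ by the map that is affine in $x$. This map is $O(\epsilon_k)$ close to the identity in the Lipschitz norm. Divide these functions and the $\xi_i$ by $\epsilon_k$, and take weak-$*$ limits in $W^{1,\infty}$ along a subsequence.

All nonlinear terms are $O(\epsilon_k^2)$ in $L^\infty$ before the division. So the limits $(Z_i,\dot\xi_i)$ are Lipschitz solutions of \eqref{lin}, with zero incoming components at $L_0$ and $L_1$. At each shock, $Z_i(s_i)-\cN\dot\xi_i$ is a linear function of $Z_{i-1}(s_i)$. We choose $\Theta$ so that this is impossible. Consider the first point from the left at which (A) or (B) fails.

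\emph{Case 1: This point is a shock $s_i$.} Then $D_i(\mu)=0$ for some eigenvalue $\mu$. Let $Y$ be a corresponding real eigenfunction of unit $L^2$ norm, and let $(s_i,t_*)$ be the subsonic interval behind the shock. Take $\Theta=\eta(x)Y(y)$, where $\eta\geq0$, $\eta=0$ for $x\leq s_i$, and $\eta(t_*)=1$.

The blocks $(s_j,s_{j+1})$ with $j<i$ are regular. By Lemma \ref{lem-ker}(ii) and induction, $Z_j=0$ on them. Hence $Z_i(s_i)=\cN\dot\xi_i$, and \eqref{identity} applies. Its left side is zero, while its right side is at least $\bar u(t_*)^{-2}$. This is a contradiction.

\emph{Case 2: This point is a sonic point $x_*\in(s_i,s_{i+1})$ with $\bar M'(x_*)<0$.} Choose $t_1\in(s_i,x_*)$ such that $\bar M>1$ on $[t_1,x_*)$. Take $\Theta=\eta(x)$, where $\eta=0$ for $x\leq t_1$ and $\eta(x_*)=1$.

The block $(s_i,t_1)$ and all earlier blocks are regular, so the limit vanishes for $x\leq t_1$. On $[t_1,x_*]$, \eqref{lin} and \eqref{zb-eq} give $\sigma=0$, $b=\eta$ and $\int_\Sigma z=0$. By \eqref{zb},
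\[
\alpha\int_\Sigma\pi=-\frac{\eta\,|\Sigma|}{\bar u^2}\qquad\text{on }[t_1,x_*].
\]
At $x_*$ the left side vanishes and the right side does not. This contradiction completes the proof.
\end{proof}

\end{document}
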